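\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\sh}{\mathsf h}
\newcommand{\din}{\partial_{\rm in}}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{A glass phase for random $K$-SAT in three dimensions\\
and the hidden log-concavity of sparse disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
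\begin{document}
\maketitle

\begin{abstract}
Random $K$-SAT is a basic mean-field model of a glass. We prove that it also has a glass phase in finite dimensions. Place $K$ Boolean variables at each site of $\Z^d$, $d\ge3$. Include each $K$-clause supported on an edge independently with a small probability, and give it an independent exponential weight. For small inverse temperature and large $K$, just above the density at which the annealed entropy vanishes, there are almost surely uncountably many pure Gibbs states, and the point-to-set correlation length is infinite. The main tool is that, conditionally on a Gibbs sample, the sparse clause weights are the image of a log-concave vector.
\end{abstract}

\section{Introduction}

The mean-field theory of random $K$-SAT now has a rigorous basis. The free energy is given by the M\'ezard--Parisi formula \cite{PanMP}. The satisfiability threshold exists \cite{Carenini}, is located by the zero-temperature version of that formula \cite{PanSAT}, and equals the one-step prediction for every $K\ge3$ \cite{DSS,AV}. Behind these results is a picture in which the Gibbs measure splits into many pure states. Does this picture survive when the variables live in space and each clause involves only nearby variables? The corresponding question has been debated for as long as spin glasses have been studied \cite{FH,NS}. Theorem~\ref{thm:main} shows that the many-states picture does survive, for a weighted $K$-SAT model on $\Z^d$ in every dimension $d\ge3$.

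To see the difficulty, take a Gibbs sample and try to replace it by an unrelated assignment inside a box of side $R$. The mismatch at the boundary costs free energy of order $R^{d-1}$. Inside the box the two assignments compete on a scale of order $R^d$. To show that the boundary wins, we have to prove that the volume terms cancel up to surface order, for regions of every size and shape. An approximation by the mean-field free energy cannot do this, since its error is proportional to the volume. Nor is there a symmetry exchanging the two competitors.

We obtain the cancellation in the mean from an entropy inequality, and we control the fluctuations by convexity. For Gaussian spin glasses, the disorder is log-concave conditionally on a Gibbs sample. This observation has been used to great effect in \cite{AL,BM,CHI,MMP}. It seems unavailable for diluted models, where most couplings are exactly zero. We show that exponential clause weights allow a change of variables which restores it, by spreading the atom at zero over an interval. This step does not use the geometry of the lattice. The sum over shapes is then handled by the coarse-graining of Fisher, Fr\"ohlich and Spencer \cite{FFS}, as in the Peierls argument of Ding and Zhuang \cite{DZ} for the random-field Ising model. A conditional expectation and an induction on scales replace the spin-flip symmetry used there.

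The theorem has definite limits. The clause size is large, the number of variables per site is tied to it, and the density lies in a window above the predicted transition. We do not treat unweighted clauses or fixed $K$ with arbitrarily large range, and we do not identify the overlap distribution. The Edwards--Anderson model is not covered.

\paragraph{A condensed history of the problem.}
Kirkpatrick, Thirumalai and Wolynes \cite{KTW} proposed that a finite-dimensional system becomes an ideal glass when the entropy of its metastable states vanishes. Bouchaud and Biroli \cite{BB} expressed this as a question about boundary conditions. If an equilibrium configuration is frozen outside a large box, does the center remember it? The associated point-to-set length was related to relaxation times in \cite{MS} and computed in a Kac limit in \cite{FM}. The analogy with the random-field Ising model \cite{BCTT}, whose ordered phase was established in \cite{BK}, suggests that three dimensions should be enough. In mean-field $K$-SAT the same entropy crisis is called condensation \cite{KMRSZ,BC}. For a two-dimensional satisfiability problem, Schwarz and Middleton \cite{SM} found numerically that the mean-field transition disappears.

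Rigorous work on lattice spin glasses has mostly concerned limits in which the model becomes mean-field. The free energy converges in the Kac limit of diluted models \cite{FT} and in the large-dimension limit of the Edwards--Anderson model \cite{MMP}, where the local overlap law has also been studied \cite{Local}. Replica symmetry breaking has been proved for long-range models \cite{Long}. See \cite{Pei} for the status of the short-range transition. None of these results gives a phase transition at a fixed finite range in a fixed dimension.

\paragraph{Outline of the paper.}
We define the model and state Theorem~\ref{thm:main} below. Section~\ref{sec:lc} proves the hidden log-concavity and the resulting concentration inequality. Section~\ref{sec:mean} computes the mean energy and entropy near the transition. Section~\ref{sec:contours} states a uniform contour estimate and derives its consequences. The estimate is proved in Section~\ref{sec:proof}. Section~\ref{sec:states} counts the pure states and completes the proof of the theorem.

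\subsection{The lattice formula}

Each site $x\in\Z^d$ carries $K$ Boolean variables, with values $\sigma_x\in\{-1,1\}^K$. A nearest-neighbor edge $e$ therefore has $2K$ variables. A clause $a$ on $e$ consists of $K$ distinct ones among them, with a sign for each. Its violation indicator $U_a(\sigma)$ equals one when all $K$ variables agree with their signs, and zero otherwise. Let $\cC_e$ be the set of clauses on $e$ and put $N=\binom{2K}K$. Then $|\cC_e|=2^KN$, and every assignment violates exactly $N$ members of $\cC_e$.

The weights $w_a$ are independent. With probability $1-p$ the clause is absent and $w_a=0$. Otherwise $w_a$ is a standard exponential variable. Write $P$ for the law of the weights. The clause density, or expected number of clauses per Boolean variable, is $\lambda=dp2^KN/K$. At inverse temperature $\beta$, put
\[
 H_e(\sigma)=\beta\sum_{a\in\cC_e}w_aU_a(\sigma),\qquad H_D=\sum_{e\in D}H_e .
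\]
For a set of sites $A$, let $E(A)$ be the edges with both ends in $A$, let $\partial A$ be those with exactly one, and let $\bar E(A)=E(A)\cup\partial A$. For finite $W$, let $\mu_W^\sigma$ be the probability measure proportional to $\exp(-H_{\bar E(W)}(\tau))$ on assignments $\tau$ equal to $\sigma$ off $W$. A \emph{Gibbs measure} has these conditional laws, and a \emph{pure state} is an extremal Gibbs measure. For small $\lambda$ the edges carrying clauses form finite components, so the Gibbs measure is unique.

We also use the torus $T=(\Z/L\Z)^d$, with $L$ a large power of two. Its Gibbs measure is $\mu=e^{-H}/Z$, with average $\langle\cdot\rangle$. Let $\Pp$ be the joint law of the weights and two independent samples $\sigma,\sigma'$ from $\mu$. The overlap on an edge is
\[
 Q_e(\sigma,\tau)=\frac1N\sum_{a\in\cC_e}U_a(\sigma)U_a(\tau).
\]
It equals one if $\sigma$ and $\tau$ agree on $e$, and is at most $2^{-j}$ if they differ in $j$ of its variables. Put $q=\E Q_e(\sigma,\sigma')$, which does not depend on $e$.

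For small $\beta$, the annealed entropy per Boolean variable is approximately $\log2-\beta^2\lambda2^{-K}$. We work just beyond the density at which it vanishes.

\begin{theorem}[The glass phase]\label{thm:main}
For every $d\ge3$ there are $\eps_0,c>0$ with the following property. Let $0<\eps\le\eps_0$, $0<\beta\le\eps^3$ and $K\ge K_0(d,\eps,\beta)$, and suppose that
\begin{equation}\label{eq:window}
 1+\eps\le\frac{\beta^2\lambda}{2^K\log2}\le1+2\eps .
\end{equation}
\begin{enumerate}
\item[(a)] Almost surely, the model on $\Z^d$ has uncountably many pure states.
\item[(b)] For every cube $W\ni0$ and all sufficiently large tori, $\E\mu_W^\sigma(\tau_0\ne\sigma_0)\le e^{-cK}$.
\item[(c)] On every large torus, $\eps/4\le q\le4\eps$.
\end{enumerate}
\end{theorem}

By (c), two independent samples rarely agree on a given edge. By (b), they almost always agree at the origin if they are made to coincide outside a cube, however large that cube is.

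Throughout, $c,C>0$ and the constants in $O(\cdot)$ depend only on $d$. We take $\eps$ small and then $K$ large in terms of $d,\eps,\beta$. The choice of $K_0$ never depends on a length scale. Put
\[
 b=\beta pN,\qquad \gamma=\beta^2pN,\qquad J=\lceil\log_2(1/\beta)\rceil .
\]
Thus $b$ is the mean energy of a fixed assignment on one edge. Condition \eqref{eq:window} says that $d\gamma/(K\log2)$ lies in $[1+\eps,1+2\eps]$. In particular, $\gamma$ is of order $K$, and $p\le\beta^2$ for large $K$.

\section{Hidden log-concavity}\label{sec:lc}

A \emph{gauge transformation} flips some Boolean variables in the assignment and reverses the corresponding signs in all clauses. It permutes the weights on each edge and preserves $\Pp$. Hence $\sigma$ is uniformly distributed, and a gauge-invariant function $f(w,\sigma)$ has the same law as $f(w,\one)$ under
\begin{equation}\label{eq:nu}
 \nu=\Pp(\,\cdot\mid\sigma=\one)\ \propto\ e^{-V}P,\qquad V=H(\one)+\log Z .
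\end{equation}
The function $V$ is convex in $w$, and $\partial_aV=\beta(U_a(\one)-\langle U_a\rangle)\in[-\beta,\beta]$.

Call a $C^1$ function $f$ of the weights \emph{$(\Lambda,D)$-regular} if, for each $w$ and each edge $e$, some probability measure $\pi$ on assignments satisfies
\[
 |\partial_af|\le\beta\Lambda\,\pi(U_a)\,\one\{e\in D\}\qquad\text{for all }a\in\cC_e .
\]
For any nonempty set $\mathcal S$ of assignments, $\log\sum_{\tau\in\mathcal S}e^{-H_D(\tau)}$ is $(1,D)$-regular. So is its average over some of the weights, and so is $H_D(\sigma)$. A signed sum of such functions, in which each edge is used at most $\Lambda$ times, is regular with constant $\Lambda$.

\begin{proposition}[Concentration]\label{prop:conc}
Let $f$ be the maximum of finitely many $(\Lambda,D_i)$-regular functions. Suppose that $|D_i|\le n$ and that there are at most $e^h$ distinct sets $D_i$. Then, for $|t|\le1/\Lambda$,
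\begin{equation}\label{eq:conc}
 \log\E e^{t(f-\E f)}\le t^2\Lambda^2\bigl((1+C\eps)\gamma n+h\bigr).
\end{equation}
This holds under the product law of the weights on any finite set of edges. It also holds under $\Pp$ if $f=f(w,\sigma)$ is gauge invariant.
\end{proposition}

The leading constant one in front of $\gamma n$ will matter. We deduce the proposition from a logarithmic Sobolev inequality. Write $\Ent(Y)=\E Y\log Y-\E Y\log\E Y$.

\begin{lemma}\label{lem:lsi}
Let $V$ be a convex function of finitely many weights with $|\partial_aV|\le\beta$, and let $\nu\propto e^{-V}P$. If $f$ is $\beta$-Lipschitz in each weight, then
\[
 \Ent_\nu(e^f)\le\frac{1+C\eps}2\,\E_\nu\,e^f\sum_{a:\,w_a>0}(1+w_a)(\partial_af)^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $\alpha=1-\beta$ and $V_+=V+\beta\sum_aw_a$. The function $V_+$ is convex and nondecreasing in each weight. The measure $\nu$ is proportional to $e^{-V_+}$ times a product of copies of $(1-p)\delta_0+pe^{-\alpha w}dw$. Define
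\[
 w(z)=\frac{(e^z-e^\eps)_+}\alpha,\qquad
 \phi(z)=\begin{cases}e^z-z,&z\ge\eps,\\ e^\eps-\eps,&z_0\le z\le\eps.\end{cases}
\]
Both functions are convex. On $z>\eps$, the image of $e^{-\phi(z)}dz$ is a multiple of $e^{-\alpha w}dw$. Choose $z_0<\eps$ so that the flat piece gives the atom its correct relative mass. Then $\nu$ is the image of the measure proportional to $e^{-\Phi}$, where
\[
 \Phi(z)=\sum_a\phi(z_a)+V_+\bigl((w(z_a))_a\bigr).
\]
Since $V_+$ is convex and nondecreasing, its composition with $w(\cdot)$ is convex. This is the hidden log-concavity.

\emph{Step 2.} We follow the argument of Bobkov and Ledoux \cite{BL}. Restrict all $z_a$ to $[z_0,R]$, and remove this restriction at the end by dominated convergence. Let $g=f\circ w$, and let
\[
 \Delta(y,z)=\sum_a\bigl[\phi(y_a)-\phi(z_a)-\phi'(z_a)(y_a-z_a)\bigr].
\]
If $z=(1-u)x+uy$ with $0<u<1$, convexity gives
$(1-u)\Phi(x)+u\Phi(y)-\Phi(z)\ge u\Delta(y,z)$.
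Let $g_u(z)$ be the supremum of $g(x)-u\Delta(y,z)$ over these representations of $z$. The Pr\'ekopa--Leindler inequality yields
\[
 \E e^{g_u}\ge\bigl(\E e^{g/(1-u)}\bigr)^{1-u}=\E e^g+u\Ent(e^g)+o(u).
\]
On the compact cube, $(g_u-g)/u$ is bounded above uniformly for small $u$. Expanding at the points where $g$ is differentiable and using Fatou's lemma, we get
\begin{equation}\label{eq:BL}
 \Ent(e^g)\le\E\,e^{g(z)}\sup_y\bigl[-\nabla g(z)\cdot(y-z)-\Delta(y,z)\bigr].
\end{equation}
The supremum splits over coordinates. If $z_a<\eps$, then $\partial g/\partial z_a=0$ and the contribution is zero.

Suppose $z_a>\eps$, and write $v=y_a-z_a$. Since $\phi(y)\ge e^y-y$ for $y\ge0$, the $a$th term of $\Delta$ is at least $\frac12e^{z_a-\eps}v^2$ when $|v|\le\eps$. By convexity it is at least $\frac12e^{z_a-\eps}\eps|v|$ otherwise. Also
\[
 \Bigl|\frac{\partial g}{\partial z_a}\Bigr|=\frac{e^{z_a}}\alpha|\partial_af|\le\frac\eps2e^{z_a-\eps},
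\]
because $\beta\le\eps^3$. The contribution to \eqref{eq:BL} is therefore at most $e^{z_a+\eps}(\partial_af)^2/(2\alpha^2)$. It remains to note that $e^{z_a}\le e^\eps(1+w_a)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
Take $\Lambda=1$, and use Lemma~\ref{lem:lsi} with $V=0$ or with $V$ from \eqref{eq:nu}. Put
\begin{equation}\label{eq:Ye}
 Y_e=\beta^2\max_\tau\sum_{a\in\cC_e:\,w_a>0}(1+w_a)U_a(\tau),\qquad Y=\max_i\sum_{e\in D_i}Y_e .
\end{equation}
Almost everywhere, the derivatives of $f$ in the positive weights are those of a maximizing function. Thus
$\Ent(e^{tf})\le\frac12(1+C\eps)t^2\E e^{tf}Y$.

The $Y_e$ are gauge invariant, so they have the same joint law under $\nu$ as under $P$. In particular, they are independent. Bounding the maximum by a sum over the $2^{2K}$ assignments on $e$ gives
\[
 \log\E e^{Y_e/\eps}\le2K+2(1+C\eps)\gamma/\eps .
\]
Since $K\le C\gamma$, we get $\eps\log\E e^{Y/\eps}\le2(1+C\eps)\gamma n+\eps h$. As in \cite{BG}, we now use the entropy inequality
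\[
 \E e^{tf}Y\le\eps\Ent(e^{tf})+\eps\,\E e^{tf}\log\E e^{Y/\eps}
\]
and absorb its first term. This shows that the derivative of $t^{-1}\log\E e^{tf}$ is at most $(1+C\eps)\gamma n+h$. Integration proves \eqref{eq:conc}.
\end{proof}

\section{Energy and entropy near the transition}\label{sec:mean}

Write $\sh$ for Shannon entropy, and define the mean energy per edge and entropy per site by
\[
 \bar e=\E H_e(\sigma),\qquad s=\sh(\sigma\mid w)/|T| .
\]
Thus $\E\log Z=-\bar e|E(T)|+s|T|$.

For $0\le t\le2\beta$ we have $\log\E e^{-tw_a}=p(-t+t^2)+O(p\beta^3)$. Consequently, for fixed assignments $\sigma,\tau$ and $\alpha,\alpha'\in[0,1]$,
\begin{equation}\label{eq:moment}
 \log\E e^{-\alpha H_e(\sigma)-\alpha'H_e(\tau)}
 =-(\alpha+\alpha')b+\bigl(\alpha^2+\alpha'^2+2\alpha\alpha'Q_e(\sigma,\tau)\bigr)\gamma+O(\beta\gamma).
\end{equation}
For a Gibbs sample, the following cavity computation replaces Gaussian integration by parts.

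\begin{lemma}\label{lem:cavity}
If $\varphi(w,\sigma)\in[0,1]$ is $\kappa$-Lipschitz in each weight, then
\[
 \E\varphi H_e(\sigma)=\E\varphi\bigl(b-2\gamma+2\gamma Q_e(\sigma,\sigma')\bigr)+O(\beta\gamma+\kappa b).
\]
In particular,
\begin{equation}\label{eq:ebar}
 \bar e=b-2\gamma(1-q)+O(\beta\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Fix $a\in\cC_e$. Let a superscript $0$ indicate that $w_a=0$, and put $u=\langle U_a\rangle^0$. Raising $w_a$ to $t$ multiplies the probability of each assignment violating $a$ by
\[
 \frac1{u+(1-u)e^{\beta t}}=1-\beta t(1-u)+O(\beta^2t^2).
\]
Integrating against $pte^{-t}dt$ gives
\[
 \E w_aU_a(\sigma)\varphi
 =p\,\E^0\langle U_a\varphi\rangle^0(1-2\beta+2\beta u)+O\bigl(p(\beta^2+\kappa)\E^0u\bigr).
\]
We have $\langle U_a\rangle\le u$ and $\E^0u\le2\E\langle U_a\rangle$. Removing the superscripts from the main term therefore costs $O(p^2\E\langle U_a\rangle)$. Multiply by $\beta$ and sum over $a$, using $\sum_aU_a=N$ and $p\le\beta^2$.
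\end{proof}

\begin{proposition}[Freezing]\label{prop:freeze}
We have $\eps/4\le q\le4\eps$ and $s\le\sh(\sigma_0\mid w)\le\eps K$.
\end{proposition}

\begin{proof}
\emph{Step 1.} For a set of edges $D$, let $I_D$ be the mutual information between $\sigma$ and the weights on $D$. Then $I_{E(T)}=(K\log2-s)|T|$. The variational formula for relative entropy, tested on $-H_e(\sigma)$, gives by \eqref{eq:moment} and \eqref{eq:ebar}
\begin{equation}\label{eq:Ie}
 I_{\{e\}}\ge-\bar e+b-\gamma-O(\beta\gamma)=\gamma\bigl(1-2q-O(\beta)\bigr).
\end{equation}
Since the weights are independent, the chain rule gives
\[
 \sum_eI_{\{e\}}\le I_{E(T)}\le\sum_aI\bigl(\sigma;w_a\mid(w_{a'})_{a'\ne a}\bigr).
\]
Each term on the right is at most the mean relative entropy of $\mu$ with respect to $\mu^0$. When $w_a=t$, this relative entropy is $\frac12\beta^2t^2u(1-u)+O(\beta^3t^3u)$. Summing as in Lemma~\ref{lem:cavity}, we find
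\begin{equation}\label{eq:two}
 d\gamma\bigl(1-2q-O(\beta)\bigr)\le K\log2-s\le d\gamma\bigl(1-q+O(\beta)\bigr).
\end{equation}
The first inequality, $s\ge0$ and \eqref{eq:window} imply $q\ge\eps/4$.

\emph{Step 2.} Let $X=-\log\mu(\sigma_0)$, where $\mu(\sigma_0)$ is the marginal probability of the sampled value at the origin. It is $\beta$-Lipschitz in each weight. Let $\varphi$ be the function of $X$ that rises linearly from zero at $\eps K/4$ to one at $\eps K/2$. Fix an edge $e$ at the origin.

Proposition~\ref{prop:conc} implies $\operatorname{Var}H_e(\sigma)\le C\gamma$, so $\E\varphi H_e(\sigma)\ge\bar e\,\E\varphi-C\sqrt\gamma$. Apply Lemma~\ref{lem:cavity} with $\kappa=4\beta/(\eps K)$ and compare with \eqref{eq:ebar}. For large $K$,
\[
 q\,\E\varphi\le\E\varphi Q_e(\sigma,\sigma')+O(\beta).
\]
If $\sigma_0$ and $\sigma_0'$ differ in more than $J$ coordinates, then $Q_e\le\beta$. Given $\sigma'_0$, there are at most $(K+1)^J$ remaining values of $\sigma_0$. Each one with $\varphi>0$ has probability at most $e^{-\eps K/4}$. Hence $\E\varphi Q_e\le2\beta$, and $\E\varphi\le C\beta/\eps\le C\eps^2$.

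Since $\Pp(X>K+t)\le e^{-t}$, we conclude that
\[
 \sh(\sigma_0\mid w)=\E X\le\eps K/2+K\E\varphi+1\le\eps K .
\]
Subadditivity gives $s\le\sh(\sigma_0\mid w)$. The second inequality in \eqref{eq:two} then gives $q\le4\eps$.
\end{proof}

Let $Z^D$ be the partition function with the edges in $D$ removed. Let
\[
 F(A)=\log\sum_{\tau_A}e^{-H_{E(A)}(\tau_A)}
\]
be the free energy of $A$ with free boundary conditions. The next two estimates have errors proportional to the size of the cut, with no error in the volume term.

\begin{lemma}\label{lem:cut}
For every set of edges $D$ and every $A\subseteq T$,
\begin{align}
 \E\,Z^D/Z&\le\exp\bigl((b-\gamma+C\eps\gamma)|D|\bigr),\label{eq:cut}\\
 \E F(A)&\ge-\bar e|E(A)|+s|A|+\tfrac12(1-C\eps)\gamma|\partial A| .\label{eq:surplus}
\end{align}
\end{lemma}

\begin{proof}
We have $Z^D/Z=\langle e^{H_D}\rangle$. Apply \eqref{eq:conc} to $H_D(\sigma)$ with $t=1$, and use $\bar e\le b-2\gamma+C\eps\gamma$. This proves \eqref{eq:cut}.

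Next, use the conditional law of $\sigma_A$ given the weights on $E(A)$ in the Gibbs variational principle. It gives
\[
 \E F(A)\ge-\bar e|E(A)|+K|A|\log2-I_{E(A)} .
\]
If a family of edge sets $D_i$ covers each edge exactly $k$ times, then $\sum_iI_{D_i}\le kI_{E(T)}$. This is Shearer's inequality for independent coordinates. It follows by expanding each $I_{D_i}$ in a common order, since conditioning on further independent weights can only increase information.

The $|T|$ translates of $E(A)$ cover each edge in direction $i$ exactly $|A|-|\partial_iA|/2$ times, where $\partial_iA$ is the part of $\partial A$ in that direction. Add single edges until every edge is covered $|A|$ times. By \eqref{eq:Ie},
\[
 I_{E(A)}+\tfrac12(1-C\eps)\gamma|\partial A|\le|A|(K\log2-s),
\]
which proves \eqref{eq:surplus}.
\end{proof}

\section{From stable contours to long-range order}\label{sec:contours}

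From now on, bounded subsets of $\Z^d$ are viewed as subsets of a sufficiently large torus. Distances and diameters use the supremum norm. A set is \emph{$*$-connected} if it is connected by steps of length one in this norm. The word \emph{connected} alone refers to nearest-neighbor steps.

Let $\cW$ be the family of finite sets with connected complement. It is closed under intersection. Write $\din A$ for the sites of $A$ with a nearest neighbor outside $A$. We use the standard fact that $\din A$ is $*$-connected when $A\in\cW$ is connected \cite[Lemma~2.1]{DP}; see also \cite{Timar}.

\subsection{Reduction to a uniform contour estimate}

We compare assignments $\tau$ with the Gibbs sample $\sigma$. A site is \emph{heavy} if they differ there in more than $J$ coordinates, and \emph{light} if they differ in at least one and at most $J$.

A \emph{contour} is a pair $(A,B)$ of disjoint finite sets with $A\in\cW$. Let $\mathcal E(A,B)$ be the assignments that are heavy on $\din A$, light on $B$, and equal to $\sigma$ off $A\cup B$. The weight of the contour is
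\begin{equation}\label{eq:weight}
 R(A,B)=\sum_{\tau\in\mathcal E(A,B)}e^{-H(\tau)}\Big/\sum_{\tau=\sigma\text{ off }A}e^{-H(\tau)} .
\end{equation}
Let $\cK_m(r)$ consist of the contours for which $B\cup\din A$ has at least $m/2$ sites and lies in a $*$-connected set $\Gamma$ with the following properties: $|\Gamma|=m$, the diameter of $\Gamma$ is at most $r$, and its bounding box contains the origin. There are at most $C^m$ such sets $\Gamma$, and a finite set is determined by its edge boundary. Hence $|\cK_m(r)|\le C^m$.

\begin{proposition}[Uniform contour estimate]\label{prop:contour}
For every $r\in\{2,4,8,\ldots\}$, all $L\ge L_0(r)$ and all $m\ge1$,
\begin{equation}\label{eq:contour}
 \Pp\Bigl(\max_{\cK_m(r)}R(A,B)>e^{-\gamma m/20}\Bigr)\le e^{-c\gamma\sqrt m}.
\end{equation}
\end{proposition}

\paragraph{Outline of the proof.}
Each edge of $\partial A$ has an energy lower by about $2\gamma$ in $\sigma$ than in a fixed assignment. A competitor inside $A$ recovers $\gamma$ of this by adapting to the boundary clauses. It recovers a further $\gamma/2$ because removing these clauses leaves a surplus of entropy. A cost of $\gamma/2$ per edge remains.

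Against this cost we have three fluctuating volume terms: the free energy of the competitors, the energy of $\sigma$, and the entropy of the small excitations around $\sigma$. Coarse-graining controls the first two directly. It controls the third once we know that this entropy is approximately local. Locality follows from \eqref{eq:contour} at smaller values of $r$, so the proof is an induction. We first derive the consequences of \eqref{eq:contour} needed for that induction.

Put
\[
 \omega_\ell(r)=2\sum_{m>\ell}\ \sum_{(A,B)\in\cK_m(r)}R(A,B).
\]
If \eqref{eq:contour} holds for $r$, then summing over $m$ gives
\begin{equation}\label{eq:omega}
 \Pp\bigl(\omega_\ell(r)>e^{-c\gamma(\ell+1)}\bigr)\le e^{-c\gamma\sqrt{\ell+1}}\qquad(\ell\ge0).
\end{equation}

\begin{lemma}\label{lem:cluster}
Fix $w$ and $\sigma$. Let $W,W'\in\cW$ lie in a cube of diameter $r$, and sample $\tau,\tau'$ independently from $\mu^\sigma_W,\mu^\sigma_{W'}$. The probability that the origin belongs to a connected component of $\{x:\tau_x\ne\sigma_x\text{ or }\tau'_x\ne\sigma_x\}$ of diameter at least $\ell$ is at most $\omega_\ell(r)$.
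\end{lemma}

\begin{proof}
Let $A$ be the set of sites that cannot be joined to infinity by a path consisting entirely of sites that are not heavy for $\tau$. Let $B$ be the light sites outside $A$. Then $A\in\cW$, $A\cup B\subseteq W$, and $\tau\in\mathcal E(A,B)$. Put $\Gamma_\tau=B\cup\din A$. Define $A',B',\Gamma_{\tau'}$ in the same way from $\tau'$.

On the event in the lemma, take the component of the origin in $A\cup B\cup A'\cup B'$ and fill its holes. The inner boundary of the result is $*$-connected and lies in $\Gamma_\tau\cup\Gamma_{\tau'}$. Let $\Gamma$ be the $*$-component of $\Gamma_\tau\cup\Gamma_{\tau'}$ containing it. Then $m=|\Gamma|>\ell$, and the bounding box of $\Gamma$ contains the origin.

At least half of $\Gamma$ belongs to one of the two sets, say $\Gamma_\tau$. Each component of $A$ has a $*$-connected inner boundary. Let $A^*$ be the union of those whose inner boundary lies in $\Gamma$, and put $B^*=B\cap\Gamma$. Then $(A^*,B^*)\in\cK_m(r)$. Moreover, $\tau=\sigma$ at every outside neighbor of $A^*\cup B^*$, by the maximality of $\Gamma$.

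For a prescribed $(A^*,B^*)$, condition on $\tau$ off $A^*\cup B^*$. The probability of this pattern is then at most $R(A^*,B^*)$. Sum over contours and over the two samples.
\end{proof}

\subsection{Locality of the entropy}

For a finite set $W$, put
\[
 S(W)=-\log\mu_W^\sigma(\sigma)=\log\sum_{\tau=\sigma\text{ off }W}e^{H(\sigma)-H(\tau)} .
\]
This is nonnegative and increasing in $W$. Its increment at a site is
\[
 \eta_x(W)=S(W)-S(W\setminus\{x\})=-\log\mu_W^\sigma(\tau_x=\sigma_x).
\]
By the Markov property, $\eta_x(W)$ depends on $W$ only through the component of $x$.

Order $\Z^d$ lexicographically, and define windows belonging to $\cW$ by
\[
 W_j(x)=\{y\succeq x:|y-x|_\infty\le2^j\}\quad(j\ge0),\qquad W_{-1}(x)=\varnothing .
\]
Put $s_j=\E\eta_0(W_j(0))$. The largest possible effect of enlarging the window is
\[
 \bar\zeta_x^{\,j}=\max\bigl\{|\eta_x(W)-\eta_x(W\cap W_{j-1}(x))|:W\in\cW,\ W\subseteq W_j(x)\bigr\}.
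\]

\begin{lemma}\label{lem:local}
For every $j\ge0$ and large $L$,
\begin{equation}\label{eq:apriori}
 s-s_j\le d\eps K2^{-j}.
\end{equation}
If \eqref{eq:contour} holds for $r=2^{j+1}$, then also
\begin{equation}\label{eq:local}
 \E\bar\zeta_x^{\,j}\le\exp(-c\gamma2^{j/2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $G_j$ be the grid of sites having a coordinate divisible by $2^j$. Its density is at most $d2^{-j}$, and its complement consists of nonadjacent cubes. For each such cube $W$, the chain rule gives $\E S(W)\le s_j|W|$. Indeed, $\E\eta_x(W)=\sh(\sigma_x\mid w,\sigma_{W^c})$ increases with $W$. Hence
\[
 s|T|\le|G_j|\,\sh(\sigma_0\mid w)+s_j|T|,
\]
and Proposition~\ref{prop:freeze} proves \eqref{eq:apriori}.

For \eqref{eq:local} we use the exchange argument of van den Berg \cite{vdB}. Take $x=0$, a set $W$ from the definition of $\bar\zeta_0^{\,j}$, and $W'=W\cap W_{j-1}(0)$. Sample $\tau,\tau'$ as in Lemma~\ref{lem:cluster}. If the disagreement component of the origin lies in $W'$, exchanging $\tau$ and $\tau'$ on it preserves their joint probability. Otherwise this component has diameter at least $\ell=\lfloor2^{j-1}\rfloor$.

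Write $\theta=\mu_W^\sigma(\tau_0=\sigma_0)$ and $\theta'=\mu_{W'}^\sigma(\tau'_0=\sigma_0)$. The exchange shows that $\theta-\theta'$ is at most the probability that $\tau_0=\sigma_0$ and the component has diameter at least $\ell$. Given $\tau_0=\sigma_0$, the law of $\tau$ is $\mu^\sigma_{W\setminus\{0\}}$. Also $W\setminus\{0\}\in\cW$, since the origin has a lexicographically smaller neighbor.

Lemma~\ref{lem:cluster} therefore gives $\theta-\theta'\le\theta\omega$, where $\omega=\omega_\ell(2^{j+1})$. Similarly, $\theta'-\theta\le\theta'\omega$. Thus $\bar\zeta_0^{\,j}\le2\omega$ whenever $\omega\le1/2$.

In all cases,
\[
 0\le\eta_0(W)\le K\log2+\sum_{e\ni0}\max_\tau H_e(\tau).
\]
Since $\max_\tau H_e(\tau)\le Y_e/\beta$, with $Y_e$ from \eqref{eq:Ye}, the right side has second moment at most $C(K/\beta)^2$. Now \eqref{eq:omega} and the Cauchy--Schwarz inequality prove \eqref{eq:local} for large $K$.
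\end{proof}

\section{Proof of the uniform contour estimate}\label{sec:proof}

We represent the free energy available to competitors in $A$ by a conditional expectation,
\[
 M(A)=\E\bigl[\log Z\mid w_{E(A)}\bigr]-\E\log Z .
\]
The three volume terms then combine into
\begin{equation}\label{eq:Theta}
 \Theta(A)=M(A)+\bigl(H_{\bar E(A)}(\sigma)-\bar e|\bar E(A)|\bigr)+\bigl(s|A|-S(A)\bigr).
\end{equation}

\subsection{The cost of one contour}

\begin{lemma}\label{lem:one}
Fix a contour $(A,B)$, and let $D=\partial A\cup\bar E(B)$. With probability at least $1-3e^{-c\gamma|D|}$,
\begin{equation}\label{eq:one}
 \log R(A,B)\le\Theta(A)-\tfrac25\gamma|D| .
\end{equation}
\end{lemma}

\begin{proof}
Put $\delta=1/100$ and $D'=D\setminus\partial A$. By \eqref{eq:weight},
\begin{equation}\label{eq:split}
 \log R(A,B)=\log\Xi+F(A)+H_{\bar E(A)}(\sigma)-S(A),
\end{equation}
where
\[
 \Xi=\sum_{\tau\in\mathcal E(A,B)}e^{-H_{E(A)}(\tau)-F(A)}\;e^{-H_{\partial A}(\tau)}\;e^{H_{D'}(\sigma)-H_{D'}(\tau)} .
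\]

\emph{Step 1.} We bound $F(A)$. Take the conditional expectation of $F(A)+F(A^c)=\log Z^{\partial A}$ given $w_{E(A)}$. It gives
\[
 F(A)=M(A)+G(A)+\E\log Z-\E F(A^c),\qquad
 G(A)=\E\bigl[\log(Z^{\partial A}/Z)\mid w_{E(A)}\bigr].
\]
By Jensen's inequality and \eqref{eq:cut}, we have $G(A)\le(b-\gamma)|\partial A|+\delta\gamma|D|$ except with probability $e^{-\delta\gamma|D|/2}$. Applying \eqref{eq:surplus} to $A^c$, we obtain on this event
\begin{equation}\label{eq:FA}
 F(A)\le M(A)-\bar e|\bar E(A)|+s|A|+\bigl(b-\tfrac32\gamma\bigr)|\partial A|+2\delta\gamma|D| .
\end{equation}

\emph{Step 2.} We bound $\Xi$. Let $\mu^D$ be the Gibbs measure with $D$ removed. Then
\[
 \mu(\sigma)=\mu^D(\sigma)\,e^{-H_D(\sigma)}\,Z^D/Z .
\]
By \eqref{eq:cut}, the event $\mathcal G=\{Z^D/Z\le e^{(b-\gamma+\delta\gamma)|D|}\}$ fails with probability at most $e^{-\delta\gamma|D|/2}$. On $\mathcal G$ we replace $Z^D/Z$ by this bound. We can then fix $\sigma$ and the weights outside $D$, and integrate $w_D$ under its product law.

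Split $\Xi$ according to the pattern of $\tau$ on $B$. There are at most $(K+1)^{J|B|}\le e^{\beta\gamma|D|}$ patterns. Bound $\sqrt\Xi$ by the sum of the square roots of the pieces. For each piece, the integral of $e^{-H_D(\sigma)}$ times its square root factors into a part on $D'$ and a part on $\partial A$.

Every edge of $D'$ has a light endpoint and no endpoint in $A$. Thus $\tau$ is fixed there by its pattern on $B$, and $Q_e(\sigma,\tau)\le1/2$. By \eqref{eq:moment}, the first factor is
\[
 \E e^{-H_{D'}(\sigma)/2-H_{D'}(\tau)/2}\le\exp\bigl((-b+\tfrac34\gamma+C\beta\gamma)|D'|\bigr).
\]
Every edge of $\partial A$ has a heavy endpoint, so $Q_e(\sigma,\tau)\le\beta$ there. The coefficients $e^{-H_{E(A)}(\tau)-F(A)}$ do not involve $w_D$, and their sum over $\tau_A$ is at most one. By the Cauchy--Schwarz inequality, the second factor is at most
\[
 \bigl(\E e^{-H_{\partial A}(\sigma)}\bigr)^{1/2}\max_\tau\bigl(\E e^{-H_{\partial A}(\sigma)-H_{\partial A}(\tau)}\bigr)^{1/2}
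 \le\exp\bigl((-\tfrac32(b-\gamma)+C\beta\gamma)|\partial A|\bigr).
\]
Combining these bounds,
\[
 \E\,\one_{\mathcal G}\sqrt\Xi\le\exp\bigl(-\tfrac12(b-\gamma)|\partial A|-\tfrac14\gamma|D'|+2\delta\gamma|D|\bigr).
\]
Markov's inequality shows that, on $\mathcal G$ and outside an event of probability $e^{-\delta\gamma|D|}$,
\[
 \log\Xi\le-(b-\gamma)|\partial A|-\tfrac12\gamma|D'|+6\delta\gamma|D| .
\]
Insert this and \eqref{eq:FA} into \eqref{eq:split}. The result is at most $\Theta(A)-(\frac12-8\delta)\gamma|D|$.
\end{proof}

\subsection{Comparing fine and coarse shapes}

Let $\cA_m$ be the family of finite sets $A$ such that $\din A$ lies in a $*$-connected set that contains the origin and has at most $m$ sites. Partition $\Z^d$ into dyadic cubes of side $2^k$, and let $A_k$ be the union of those that are at least half filled by $A$. Thus $A_0=A$.

The discrete Poincar\'e inequality says that, in a box with sides at most $2^{k+1}$, the smaller of the parts inside and outside $A$ has size at most $C2^k$ times the number of edges of $\partial A$ in that box. Summing over cubes gives
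\begin{equation}\label{eq:symdiff}
 |A\triangle A_k|\le C2^km\qquad(A\in\cA_m).
\end{equation}
The next lemma is the coarse-graining of \cite{FFS}, in the form we need.

\begin{lemma}\label{lem:chain}
Let $X(A)$ be random variables indexed by finite sets, with $X(\varnothing)=0$. Suppose that
\[
 \log\E e^{t(X(A)-X(A'))}\le vt^2|A\triangle A'|\qquad\text{for }|t|\le v^{-1/2}.
\]
Then, for every $k_0\ge0$,
\[
 \E\max_{A\in\cA_m}|X(A_{k_0})|\le C\sqrt v\,m\,2^{-k_0/3}.
\]
\end{lemma}

\begin{proof}
Consider two cubes of side $2^k$ that share a face, exactly one of which lies in $A_k$. By the Poincar\'e inequality, their union contains at least $c2^{k(d-1)}$ edges of $\partial A$. There are therefore at most $n_k=Cm2^{-k(d-1)}$ such pairs. They determine $A_k$, which is empty if $n_k<1$.

Choose a site of $\din A$ in each pair. The $*$-connected set in the definition of $\cA_m$ can be traversed from the origin in at most $2m$ steps. Listed in this order, the chosen sites have increments of total length at most $2m$. Counting these increments, and the $2d$ possible pairs at each site, shows that for $n_k\ge1$ the logarithm of the number of possible sets $A_k$ is at most
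\[
 Cn_k\log(2+m/n_k)\le C(k+1)m4^{-k}.
\]
Here we used $d\ge3$.

By \eqref{eq:symdiff}, $|A_k\triangle A_{k+1}|\le C2^km$. For $0<t\le v^{-1/2}$ it follows that
\[
 \E\max_{A\in\cA_m}|X(A_k)-X(A_{k+1})|\le C(k+1)m4^{-k}/t+Cvt2^km .
\]
Take $t=2^{-3k/2}v^{-1/2}$ and sum over $k\ge k_0$.
\end{proof}

Proposition~\ref{prop:conc} verifies the hypothesis, with $v=C\gamma$, for the energy term in \eqref{eq:Theta}. It also does so for $M$. Indeed, if $A'\subseteq A$, condition on $w_{E(A')}$. Then $M(A)-M(A')$ is a centered regular function of the independent weights on at most $2d|A\setminus A'|$ edges. For a general pair of sets, pass through their intersection and use the Cauchy--Schwarz inequality. Thus
\begin{equation}\label{eq:easy}
 \E\max_{A\in\cA_m}\Bigl(|M(A)|+\bigl|H_{\bar E(A)}(\sigma)-\bar e|\bar E(A)|\bigr|\Bigr)\le C\sqrt\gamma\,m .
\end{equation}
For the entropy we apply Lemma~\ref{lem:chain} separately to each window size.

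\begin{lemma}\label{lem:entropy}
Suppose that \eqref{eq:local} holds for $0\le j\le j_*$. Then
\[
 \E\max_A\bigl|S(A)-s_{j_*}|A|\bigr|\le C\sqrt\gamma\,m,
\]
where the maximum is over $A\in\cA_m\cap\cW$ whose components have diameter at most $2^{j_*}$.
\end{lemma}

\begin{proof}
Put
\[
 \zeta_x^j(A)=\eta_x(A\cap W_j(x))-\eta_x(A\cap W_{j-1}(x)),\qquad \zeta_x^j=\zeta_x^j(\Z^d).
\]
Both quantities are bounded in absolute value by $\bar\zeta_x^{\,j}$, and $\E\zeta_x^j=s_j-s_{j-1}$. Remove the sites of $A$ in lexicographic order. The bound on its components gives
\[
 S(A)=\sum_{x\in A}\eta_x(A\cap W_{j_*}(x))=\sum_{j=0}^{j_*}\sum_{x\in A}\zeta_x^j(A).
\]
Fix $j$ and put $k=9dj$. Define
\[
 X(A)=\sum_{x\in A}(\zeta_x^j-\E\zeta_x^j),\qquad
 U=(A\triangle A_k)\cup\{x\in A:W_j(x)\not\subseteq A\}.
\]
The set $U$ has at most $C2^km$ sites, all within distance $2^k$ of $\din A$. Moreover,
\begin{equation}\label{eq:three}
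 \Bigl|\sum_{x\in A}\zeta_x^j(A)-(s_j-s_{j-1})|A|\Bigr|
 \le|X(A_k)|+3\sum_{x\in U}\bar\zeta_x^{\,j}+|U|\,\E\bar\zeta_0^{\,j}.
\end{equation}
We bound the expected maximum of each term by $C\sqrt\gamma\,m2^{-j}$. For the last term this follows from \eqref{eq:local}.

Each $\zeta_x^j(A)$ is a signed sum of four logarithms of partition functions on the edges touching $W_j(x)$. A signed sum of these variables over $n$ sites is therefore regular with $\Lambda\le C2^{dj}$, on at most $C2^{dj}n$ edges. Hence Lemma~\ref{lem:chain} applies to $X$ with $v=C\gamma2^{3dj}$. It bounds the first term by $C\sqrt\gamma\,m2^{-3dj/2}$.

For the middle term put $\ell=2^{16dj}$. If $m\ge\ell$, let $V$ be the union of the dyadic cubes of side $\ell$ within distance $\ell$ of the $*$-connected set in the definition of $\cA_m$. These form a connected family of at most $Cm/\ell$ cubes, one of which contains the origin. If $m<\ell$, let $V$ be a fixed cube of side $C\ell$ around the origin. In both cases $U\subseteq V$ and $|V|\le C\ell^dm$, and there are at most $e^{Cm/\ell}$ possibilities for $V$. Put
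\[
 f_V=\max\Bigl\{\sum_{x\in U'}\bar\zeta_x^{\,j}:U'\subseteq V,\ |U'|\le C2^km\Bigr\}.
\]
For large $K$, \eqref{eq:local} gives $\E f_V\le|V|\,\E\bar\zeta_0^{\,j}\le m2^{-j}$.

The function $f_V$ is a maximum of regular functions whose edge sets depend only on $U'$. The logarithm of the number of sets $U'$ is at most $C(j+1)2^km$. Proposition~\ref{prop:conc} thus gives
\[
 \log\E e^{t(f_V-\E f_V)}\le C\gamma2^{12dj}mt^2\qquad\text{for }|t|\le c2^{-dj}.
\]
With $t=2^{-14dj}\gamma^{-1/2}$, we obtain
\[
 \E\max_V(f_V-\E f_V)\le\frac{Cm}{\ell t}+C\gamma2^{12dj}mt\le C\sqrt\gamma\,m2^{-2dj}.
\]
Summing \eqref{eq:three} over $j$ completes the proof.
\end{proof}

\subsection{The induction on scales}

\begin{proof}[Proof of Proposition~\ref{prop:contour}]
Let $(A,B)\in\cK_m(r)$. Joining its set $\Gamma$ to the origin shows that $A\in\cA_{2m}$. Every coordinate line meeting $A$ also meets $\din A$. Hence each section of $A$ by a coordinate hyperplane has at most $m$ sites, and $|A|\le(r+1)m$.

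\emph{Step 1.} We claim that
\begin{equation}\label{eq:Smax}
 \E\max_{\cK_m(r)}\bigl(s|A|-S(A)\bigr)\le C(\sqrt\gamma+\eps K)m,
\end{equation}
provided that either $r=2$ or \eqref{eq:contour} holds at all smaller scales. For $r=2$, this follows from $S\ge0$ and $s\le\eps K$.

Otherwise write $r=2^{j+2}$. By Lemma~\ref{lem:local}, \eqref{eq:local} holds for all indices up to $j$. Remove the grid $G_j$ from $A$, and put $A'=A\setminus G_j$. At most $5d$ hyperplanes of the grid meet $A$, so $|A\setminus A'|\le5dm$.

The set $A'$ belongs to $\cW$, and its components have diameter at most $2^j$. It also belongs to $\cA_{Cm}$. Indeed, every removed site is joined to $\din A$ inside its hyperplane section, so we can add these sites and their neighbors to $\Gamma$ and keep it $*$-connected.

Since $S(A)\ge S(A')$,
\[
 s|A|-S(A)\le s|A\setminus A'|+(s-s_j)|A'|+\bigl(s_j|A'|-S(A')\bigr).
\]
The first term is at most $C\eps Km$. So is the second, by \eqref{eq:apriori} and $|A'|\le(r+1)m$. Lemma~\ref{lem:entropy} bounds the third and proves \eqref{eq:Smax}. The constant does not grow with $r$.

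\emph{Step 2.} Put $f=\max_{\cK_m(r)}\Theta(A)$. By \eqref{eq:easy} and \eqref{eq:Smax}, we have $\E f\le\gamma m/40$ once $\eps$ is small and $K$ is large.

Each $\Theta(A)$ is gauge invariant and $(2,\bar E(A))$-regular, because $S(A)-H_{\bar E(A)}(\sigma)$ is the logarithm of a partition function. The isoperimetric inequality and $d\ge3$ give $|\bar E(A)|\le Cm^{3/2}$. Apply Proposition~\ref{prop:conc} with $h\le Cm$ and $t=c/\sqrt m$. It yields
\begin{equation}\label{eq:tail}
 \Pp(f>\gamma m/20)\le e^{-c\gamma\sqrt m}.
\end{equation}
The induction hypothesis entered only through the bound on $\E f$. In particular, the constant in \eqref{eq:tail} is the same at every scale.

Finally, every site of $B\cup\din A$ is an endpoint of an edge in the set $D$ of Lemma~\ref{lem:one}. Thus $|D|\ge m/4$. A union bound over at most $C^m$ contours shows that, except with probability $e^{-c\gamma m}$,
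\[
 \log R(A,B)\le f-\gamma m/10\qquad\text{for all }(A,B)\in\cK_m(r).
\]
Together with \eqref{eq:tail}, this proves \eqref{eq:contour} for $r$ and completes the induction.
\end{proof}

\section{Counting the pure states}\label{sec:states}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (c) is in Proposition~\ref{prop:freeze}. For (b), apply Lemma~\ref{lem:cluster} with $W'=\varnothing$ and $\ell=0$, and then use \eqref{eq:omega}.

To prove (a), let $L\to\infty$ along a subsequence for which the law of $(w,\sigma)$ converges locally. We keep the notation $\Pp$ for the limit, which is translation invariant. The marginal law of $w$ is fixed, so expectations of all bounded measurable local functions converge. Hence the conditional law $\bar\mu^w$ of $\sigma$ given $w$ is almost surely a Gibbs measure. By \eqref{eq:ebar} and (c),
\begin{equation}\label{eq:low}
 \E H_e(\sigma)\le b-2\gamma+C\eps\gamma .
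\end{equation}

Almost surely, $\mu_W^\sigma$ converges as $W\uparrow\Z^d$ to a pure state $\pi=\pi(w,\sigma)$. Given $w$ and $\pi$, the assignment $\sigma$ has law $\pi$. This is the extremal decomposition of $\bar\mu^w$ \cite[Chapter~7]{Georgii}. By (b), two independent samples from $\pi$ have mean overlap
\begin{equation}\label{eq:qstar}
 q_*\ge1-2e^{-cK}.
\end{equation}

The event that the conditional law of $\pi$ given $w$ is purely atomic is translation invariant. It therefore has probability zero or one. If it has probability zero, then (a) follows. Suppose instead that it has probability one.

Let $\alpha(w,\sigma)$ be the mass of the atom $\pi(w,\sigma)$, and fix a clause $a$. The function $\alpha$ is translation invariant. Approximating it in $L^1$ by local functions and translating them away from $a$, we see that it is almost surely equal to a function not depending on $w_a$.

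Let $w^0$ be $w$ with $w_a$ replaced by zero. On the torus we have $\mu\le e^{\beta w_a}\mu^0$. The law of $(w^0,\sigma)$ is therefore at most a constant times the law of $(w,\sigma)$, and this inequality passes to the limit. It follows that
\[
 \alpha(w,\sigma)=\alpha(w^0,\sigma)\qquad\text{almost surely}.
\]
Now $\pi(w,\sigma)$ is obtained from $\pi(w^0,\sigma)$ by multiplying by $e^{-\beta w_aU_a}$ and normalizing. This operation is one-to-one, and the atoms have total mass one. Thus changing $w_a$ reweights the assignments inside each pure state, but leaves the masses of the states unchanged.

We can consequently repeat the proof of Lemma~\ref{lem:cavity}, with $\varphi=1$, inside each pure state and then average over the states. By \eqref{eq:qstar}, this gives
\[
 \E H_e(\sigma)=b-2\gamma(1-q_*)+O(\beta\gamma)=b+O(\beta\gamma),
\]
which contradicts \eqref{eq:low}. The extremal decomposition is therefore almost surely not purely atomic, and there are uncountably many pure states.
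\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} D. Achlioptas and F. Vorobyev, \emph{The random $k$-SAT threshold}, arXiv:2612.21251.

\bibitem{AL} P. M. Aronow and P. Lopatto, \emph{Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model}, arXiv:2609.09103.

\bibitem{BC} V. Bapst and A. Coja-Oghlan, \emph{The condensation phase transition in the regular $k$-SAT model}, Proc. APPROX/RANDOM (2016).

\bibitem{vdB} J. van den Berg, \emph{A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet}, Comm. Math. Phys. \textbf{152} (1993), 161--166.

\bibitem{BCTT} G. Biroli, C. Cammarota, G. Tarjus and M. Tarzia, \emph{Random-field-like criticality in glass-forming liquids}, Phys. Rev. Lett. \textbf{112} (2014), 175701.

\bibitem{BG} S. G. Bobkov and F. G\"otze, \emph{Exponential integrability and transportation cost related to logarithmic Sobolev inequalities}, J. Funct. Anal. \textbf{163} (1999), 1--28.

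\bibitem{BL} S. G. Bobkov and M. Ledoux, \emph{From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities}, Geom. Funct. Anal. \textbf{10} (2000), 1028--1052.

\bibitem{BB} J.-P. Bouchaud and G. Biroli, \emph{On the Adam--Gibbs--Kirkpatrick--Thirumalai--Wolynes scenario for the viscosity increase in glasses}, J. Chem. Phys. \textbf{121} (2004), 7347--7354.

\bibitem{BM} J. Boursier and J.-C. Mourrat, \emph{Free energy of non-convex multi-species Ising spin glasses with external fields}, arXiv:2610.18350.

\bibitem{BK} J. Bricmont and A. Kupiainen, \emph{Phase transition in the 3d random field Ising model}, Comm. Math. Phys. \textbf{116} (1988), 539--572.

\bibitem{Carenini} G. Carenini, \emph{A polynomial scaling window for random $K$-SAT and a proof of the satisfiability conjecture}, ECCC Report TR26-229 (2026).

\bibitem{CHI} H.-B. Chen, F.-H. Ho and V. Issa, \emph{Free energy of non-convex vector spin glasses}, arXiv:2610.18744.

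\bibitem{DP} J.-D. Deuschel and A. Pisztora, \emph{Surface order large deviations for high-density percolation}, Probab. Theory Relat. Fields \textbf{104} (1996), 467--482.

\bibitem{DSS} J. Ding, A. Sly and N. Sun, \emph{Proof of the satisfiability conjecture for large $k$}, Ann. of Math. (2) \textbf{196} (2022), 1--388.

\bibitem{DZ} J. Ding and Z. Zhuang, \emph{Long range order for random field Ising and Potts models}, Comm. Pure Appl. Math. \textbf{77} (2024), 37--51.

\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich and T. Spencer, \emph{The Ising model in a random magnetic field}, J. Statist. Phys. \textbf{34} (1984), 863--870.

\bibitem{FH} D. S. Fisher and D. A. Huse, \emph{Equilibrium behavior of the spin-glass ordered phase}, Phys. Rev. B \textbf{38} (1988), 386--411.

\bibitem{FM} S. Franz and A. Montanari, \emph{Analytic determination of dynamical and mosaic length scales in a Kac glass model}, J. Phys. A \textbf{40} (2007), F251.

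\bibitem{FT} S. Franz and F. L. Toninelli, \emph{The Kac limit for diluted spin glasses}, Internat. J. Modern Phys. B \textbf{18} (2004), 675--679.

\bibitem{Georgii} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., De Gruyter (2011).

\bibitem{KTW} T. R. Kirkpatrick, D. Thirumalai and P. G. Wolynes, \emph{Scaling concepts for the dynamics of viscous liquids near an ideal glassy state}, Phys. Rev. A \textbf{40} (1989), 1045--1054.

\bibitem{KMRSZ} F. Krzakala, A. Montanari, F. Ricci-Tersenghi, G. Semerjian and L. Zdeborov\'a, \emph{Gibbs states and the set of solutions of random constraint satisfaction problems}, Proc. Natl. Acad. Sci. USA \textbf{104} (2007), 10318--10323.

\bibitem{MMP} E. Marinari, J.-C. Mourrat and G. Parisi, \emph{The Edwards--Anderson model in large dimension}, arXiv:2612.39737.

\bibitem{MS} A. Montanari and G. Semerjian, \emph{Rigorous inequalities between length and time scales in glassy systems}, J. Statist. Phys. \textbf{125} (2006), 23--54.

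\bibitem{NS} D. L. Stein and C. M. Newman, \emph{Spin Glasses and Complexity}, Princeton University Press (2013).

\bibitem{PanMP} D. Panchenko, \emph{The M\'ezard--Parisi formula}, arXiv:2610.39545.

\bibitem{PanSAT} D. Panchenko, \emph{The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula}, arXiv:2611.35973.

\bibitem{Pei} Y. R. Pei, \emph{Towards the spin-glass transition in finite dimensions via blue percolation}, arXiv:2609.22301.

\bibitem{SM} J. M. Schwarz and A. A. Middleton, \emph{Percolation of unsatisfiability in finite dimensions}, Phys. Rev. E \textbf{70} (2004), 035103.

\bibitem{Timar} \'A. Tim\'ar, \emph{Boundary-connectivity via graph theory}, Proc. Amer. Math. Soc. \textbf{141} (2013), 475--480.

\bibitem{Local} \emph{The local overlap law for the Edwards--Anderson model in high dimension}, preprint, arXiv:2612.47098.

\bibitem{Long} \emph{Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field}, preprint, arXiv:2612.47081.

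\end{thebibliography}
\end{document}
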